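\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\usepackage{hyperref}

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Generic soliton resolution]{Soliton resolution for generic nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

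\begin{abstract}
We prove soliton resolution for $(i\partial_t+\Delta)u=V(x)u+g(x,|u|^2)u$ in dimensions $3\leq d\leq 5$, for a Baire generic smooth energy-subcritical nonlinearity $g$. The result holds for every solution that stays bounded in $H^1$, with no assumption of symmetry or smallness and no spectral hypothesis. If $g$ decays in $x$, each such solution is asymptotic to a free wave plus a single bound state, up to phase. In general, it splits into finitely many bound states and a dispersive part. The main step is to show that for generic $g$, a solution that does not radiate is a standing wave.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of nonlinear Schr\"odinger equations (NLS) of the form
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta)u=f(x,|u|^2)u,\qquad f(x,s)=V(x)+g(x,s),\\
u(0)=u_0\in H^1(\R^d),
\end{cases}
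\end{equation}
in dimensions $3\leq d\leq 5$. We fix a real Schwartz potential $V$ (possibly zero), an energy-subcritical growth rate $0<p<\frac{2}{d-2}$, and a decay rate $\sigma\geq0$. The nonlinearity ranges over the Fr\'echet space $\G$ of smooth functions $g:\R^d\times[0,\infty)\to\R$ such that $g(x,0)=0$ and
\begin{equation}\label{seminorm}
\|g\|_k:=\max_{|\alpha|+j\leq k}\ \sup_{x,s}\ \jb{x}^{\sigma}\jb{s}^{j-p}|\partial_x^\alpha\partial_s^jg(x,s)|<\infty\qtq{for all}k\geq0.
\end{equation}
A property holds for \emph{generic} $g$ if it holds on a dense $G_\delta$ subset of $\G$. When $(d,p,\sigma)=(3,1,0)$, the space $\G$ contains the focusing cubic nonlinearity $g=-s$.

The conserved \emph{mass} and \emph{energy} are
\[
M(u)=\int_{\R^d}|u|^2\,dx,\qquad E_f(u)=\frac12\int_{\R^d}\Bigl[|\nabla u|^2+\int_0^{|u|^2}f(x,s)\,ds\Bigr]dx.
\]
We call a solution \emph{bounded} if it exists for all $t\geq0$ and $\sup_{t\geq0}\|u(t)\|_{H^1}<\infty$. If $p<\frac2d$, the conservation laws show that every solution is bounded. A \emph{bound state} of $f$ is a function $Q\in H^1$ (we allow $Q=0$) that solves
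\begin{equation}\label{qeq}
-\Delta Q+\omega Q+f(x,|Q|^2)Q=0
\end{equation}
for some $\omega\in\R$. It gives rise to the \emph{standing wave} $e^{i\omega t}Q$.

The soliton resolution conjecture predicts that a bounded solution eventually decouples into solitary waves and a free wave. For the $3d$ focusing cubic NLS, bounded solutions below the ground state threshold scatter. The scattering theory in this region is due to Holmer and Roudenko \cite{HR} and Duyckaerts, Holmer, and Roudenko \cite{DHR}. Dodson and Murphy \cite{DM} gave a short proof that combines a scattering criterion with an interaction Morawetz inequality. See \cite{Yang} for the complementary blowup result, \cite{SZ} for the $3d$ energy-critical problem, and \cite{NS} for radial solutions slightly above the threshold. These arguments depend on the sign of a virial quantity, which is lost at higher energies.

For large solutions, Tao \cite{Tao1,Tao2,Tao3} showed in several settings that $u$ is the sum of a free wave and a weakly bound part, and that in high dimensions the latter approaches a compact attractor. Liu and Soffer \cite{LS} obtained decompositions of this type for radial solutions with general interactions. What has been missing is a rigidity theorem that identifies the bound part. Such theorems are known for small solutions under a Fermi golden rule condition \cite{CM,SW,TY}, following ideas of Sigal \cite{Sigal}. For large solutions they are known in the presence of special structure, as for integrable equations \cite{BJM}, radial energy-critical wave equations \cite{DKM,JL}, self-dual equations \cite{KKO}, and nonlinearities concentrated at a point \cite{KK}. Komech \cite{Komech} has conjectured that attraction to standing waves holds for generic Hamiltonian equations with phase invariance.

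We prove that resolution holds for generic equations of the form \eqref{nls}. The statement is simplest when the nonlinearity decays in $x$.

\begin{theorem}\label{T1}
Let $\sigma\geq1$. For generic $g\in\G$, the following holds. If $u$ is a bounded solution to \eqref{nls}, then there exist $u_+\in H^1$, a bound state $Q$, and phases $\theta(t)\in\R$ such that
\[
\lim_{t\to\infty}\bigl\|u(t)-e^{it\Delta}u_+-e^{i\theta(t)}Q\bigr\|_{\dot H^1}=0.
\]
If $d=5$, the convergence holds in $H^1$.
\end{theorem}

Without decay, several bound states may be present, and they may drift to infinity. To describe them, let $\HH(g)$ be the closure in $C^\infty_{\rm loc}(\R^d\times[0,\infty))$ of the set of spatial translates of $V+g$.

\begin{theorem}\label{T2}
Let $\sigma\geq0$. For generic $g\in\G$, the following holds. If $u$ is a bounded solution to \eqref{nls}, then there exists $u_+\in H^1$ such that every sequence $t_n\to\infty$ has a subsequence along which
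\begin{equation}\label{decomp}
u(t_n)=e^{it_n\Delta}u_++\sum_{j=1}^JQ_j(\cdot-x_{j,n})+e_n.
\end{equation}
Here $J\geq0$ is bounded in terms of $\sup_t\|u(t)\|_{H^1}$, we have $|x_{j,n}-x_{k,n}|\to\infty$ for $j\neq k$, and $Q_j$ is a nonzero bound state of
\[
f_j=\lim_{n\to\infty}(V+g)(\cdot+x_{j,n},\cdot)\in\HH(g).
\]
The error $e_n$ tends to zero in $L^m$ for $2<m<\frac{2d}{d-2}$. If $d=5$, it tends to zero in $H^1$, and if $\sigma\geq1$, it tends to zero in $\dot H^1$.
\end{theorem}

In particular, bound states are generically the only obstruction to scattering. This gives an analogue of scattering below the ground state that requires no virial or Morawetz inequality.

\begin{corollary}\label{C}
Let $V=0$ and let $g$ be as in Theorem~\ref{T2}. If a bounded solution does not scatter in $H^1$ as $t\to\infty$, then there are $J\geq1$ and nonzero bound states $Q_j$ of coefficients $f_j\in\HH(g)$ with
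\[
\sum_{j=1}^JM(Q_j)\leq M(u_0)\qtq{and}\sum_{j=1}^JE_{f_j}(Q_j)\leq E_g(u_0).
\]
\end{corollary}

Theorem~\ref{T2} applies to suitable arbitrarily small smooth perturbations of the $3d$ focusing cubic NLS. It does not apply to the pure power itself, for which the conjecture remains open. Our perturbations depend on $x$ and break Galilean invariance, which is why no traveling waves appear in \eqref{decomp}. When $d=3,4$ we do not exclude an escape of mass to zero frequency, and if in addition $\sigma<1$ we obtain only the $L^m$ decay of the error.

The word `generic' cannot be dropped. Indeed, choose $V_1\in C_c^\infty$ so that $-\Delta+V+V_1$ has eigenvalues $-\omega_1<-\omega_2<0$, with eigenfunctions $\phi_1>0$ and $\phi_2$. For small $\eps>0$, the function $u=e^{i\omega_1t}\phi_1+\eps e^{i\omega_2t}\phi_2$ obeys $|u|^2\geq\eta>0$ on the support of $V_1$. It therefore solves \eqref{nls} with $g=V_1(x)\zeta(s)$, where $\zeta(0)=0$ and $\zeta=1$ on $[\eta,\infty)$.

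The proof rests on a classification of \emph{nonradiative} solutions, meaning those with no free wave component as $t\to\pm\infty$ (Theorem~\ref{T:R}). These solutions are smooth. We add to $g$ a term of the form $\lambda^{-k}\cos(\lambda[s+L|x-z|^2])$, which is small in $C^{k-1}$ for large $\lambda$. It acts as a source with phase $\lambda[|u|^2+L|x-z|^2]$. This phase is stationary in $x$ at a point near $z$. If $\partial_t|u|^2\neq0$ there, the source emits a wave of frequency about $\lambda^{1/2}$ whose size is a fixed power of $\lambda$. The unperturbed nonlinearity is too smooth to cancel this wave. A Baire category argument then shows that generically $|u|$ is independent of time.

The reduction to nonradiative solutions and the double Duhamel argument in Section~\ref{S6} follow Tao \cite{Tao2}, and the term `nonradiative' is borrowed from the work of Duyckaerts, Kenig, and Merle on wave equations. As in \cite{DM,Tao1}, the distant past is controlled by the dispersive estimate. The principle that a nonlinearity forces radiation by spreading the time spectrum underlies \cite{KK,Sigal,SW}. Genericity in an $x$-dependent nonlinearity is a familiar hypothesis for dissipative equations (see e.g. \cite{BP}). To our knowledge, the use of a rapidly oscillating nonlinearity to obtain rigidity is new.

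Section~\ref{S2} contains notation and the basic estimates. In Section~\ref{S3} we study nonradiative solutions for an arbitrary nonlinearity, and in Section~\ref{S4} we classify them for a generic one. Section~\ref{S5} rules out continua of bound states of equal energy, which is needed only for Theorem~\ref{T1}. The main results are proved in Section~\ref{S6}.

\section{Preliminaries}\label{S2}

Throughout we set
\[
q=\tfrac{2d}{d-2},\qquad r=12,\qquad \nu=\tfrac{q}{2p},
\]
so that $3<q<r$ and $\nu>\frac d2$. Primes on exponents denote H\"older duals, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. We write $P_N$, $P_{\leq N}$, $P_{>N}$ for the Littlewood--Paley projections in $x$. We write $\Pi_K$ for the smooth projection in $(t,x)\in\R^{1+d}$ whose symbol equals one on the ball of radius $K$ and vanishes outside the ball of radius $2K$.

Our solutions do not decay in time, so we use uniformly local norms:
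\begin{gather*}
\|b\|_Z=\sup_I\|b\|_{L^2(I;L^q+L^r)},\qquad \|h\|_{Z'}=\sup_I\|h\|_{L^2(I;L^{q'}\cap L^{r'})},\\
\|b\|_Y=\sup_{I,D}\|b\|_{L^2(I\times D)}.
\end{gather*}
Here $I$ ranges over unit intervals and $D$ over unit cubes. These norms are translation invariant, and $\|b\|_Y\lesssim\|b\|_Z$.

\subsection{Linear estimates}
We use the dispersive estimate, the Strichartz estimates including the endpoint \cite{KT}, and the local smoothing estimate \cite{CS}
\begin{equation}\label{ls}
\|e^{it\Delta}P_N\psi\|_{L^2(\R\times D)}\lesssim N^{-\frac12}\|\psi\|_{L^2}.
\end{equation}
Note that $\|e^{it\Delta}\|_{L^{r'}\to L^r}\lesssim|t|^{-5/4}$ for $|t|\geq1$. Hence for $h\in Z'$ we may define
\[
G_\pm h(t)=-i\int_{\pm\infty}^te^{i(t-s)\Delta}h(s)\,ds.
\]
These operators commute with space-time translations and satisfy $\LL G_\pm h=h$, where $\LL=i\partial_t+\Delta$.

\begin{lemma}\label{L:lin}
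There exists $c_0>0$ such that for $K\geq1$,
\[
\|G_\pm h\|_Z\lesssim\|h\|_{Z'}\qtq{and}\|(1-\Pi_K)G_\pm h\|_Y\lesssim K^{-c_0}\|h\|_{Z'}.
\]
\end{lemma}

\begin{proof}
It suffices to treat $b=G_-h$ on $I=[0,1]$ with $\|h\|_{Z'}=1$. For $T\geq1$, the times $s<-T$ contribute $O(T^{-1/4})$ in $L_t^\infty L_x^r$. Taking $T=1$ and using the endpoint Strichartz estimate for $s\geq-1$ gives the first bound.

Let $(\frac83,m)$ be admissible. By \eqref{ls}, Strichartz, the Christ--Kiselev lemma \cite{CK}, and Bernstein, the times $s\geq-T$ contribute to $\|P_Nb\|_{L^2(I\times D)}$ at most
\[
CN^{-\frac12}\|P_Nh\|_{L^{8/5}([-T,1];L^{m'})}\lesssim N^{-\frac14}T.
\]
Summing over dyadic frequencies above $N\geq 1$ and choosing $T=N^{1/5}$, we obtain $\|P_{>N}b\|_Y\lesssim N^{-1/20}$. The equation $\LL b=h$ gives $\|\nabla_{t,x}P_{\leq N}b\|_Y\lesssim N^2$. Thus
\[
\|(1-\Pi_K)b\|_Y\lesssim N^{-\frac1{20}}+N^2K^{-1},
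\]
and we take $N\sim K^{1/4}$.
\end{proof}

\subsection{Local theory and nonlinear estimates}
We call $f=V_*+g_*$ a \emph{coefficient} if $V_*$ is zero or a translate of $V$, and $g_*$ belongs to the space $\G$ defined with $\sigma=0$. We write $[f]_k$ for the corresponding seminorms of $g_*$. The set $\HH(g)$ is compact in $C^\infty_{\rm loc}$, is translation invariant, and consists of coefficients with $[f]_k\leq\|g\|_k$. If $\sigma>0$, its only elements are zero and the translates of $V+g$. In this section and the next, implicit constants depend on $f$ only through $V$ and finitely many $[f]_k$.

Write $F(u)=f(x,|u|^2)u$, and set
\[
w(u)=|u|^2\jb{u}^{2p-2},\qquad W_u=|V_*|+|\nabla V_*|+w(u).
\]
Then
\begin{equation}\label{ptwise}
|F(u)-F(v)|\lesssim(W_u+W_v)|u-v|,\qquad|\nabla[F(u)]|\lesssim W_u(|u|+|\nabla u|).
\end{equation}
If $u$ is bounded in $H^1$, then $W_u$ is bounded in $L^1\cap L^\nu$, and so $F(u)$ is bounded in $L^1\cap L^{q'}\subset H^{-1}$. H\"older's inequality gives
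\begin{equation}\label{holder}
\|Ub\|_{Z'}\lesssim\|U\|_{L_t^\infty(L^{6/5}\cap L^{d/2})}\|b\|_Z.
\end{equation}

A solution is a weakly continuous $H^1$-valued function that satisfies the Duhamel formula. By the subcritical local theory \cite[Chapter~4]{Caz}, solutions are unique, are continuous in $H^1$, and conserve mass and energy. Moreover,
\begin{equation}\label{locstr}
\|u\|_{L^\infty(I;H^1)}\leq A\qtq{implies}\|u\|_{L^2(I;W^{1,q})}\lesssim_A1\qtq{when}|I|=1.
\end{equation}
For a solution, a bound in $L_t^\infty H^1$ also controls
\[
\|u\|_{\mathcal E}:=\|u\|_{L_t^\infty H^1}+\|\partial_tu\|_{L_t^\infty H^{-1}}.
\]

The next lemma says that on a unit time interval, $W_u$ is essentially supported in a bounded number of cubes.

\begin{lemma}\label{L:W}
After decreasing $c_0\in(0,1)$, we have
\[
\|W_ub\|_{Z'}\lesssim_A\|b\|_Z^{1-c_0}\|b\|_Y^{c_0}\qtq{whenever}\|u\|_{\mathcal E}\leq A.
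\]
\end{lemma}

\begin{proof}
Fix a unit interval $I$ and $0<\eta<1$, and let $v=P_{\leq1/\eta}u$. Then $\|u(t)-v(t)\|_{L^2}\lesssim\eta$. Tiling $\R^d$ by unit cubes and using Sobolev embedding,
\[
\sum_D\|v\|_{L^\infty(I\times D)}^2\lesssim\|v\|_{H^1(I;H^d)}^2\lesssim\eta^{-C}.
\]
Thus $|v|\leq\eta$ outside $O(\eta^{-C-2})$ of the sets $I\times D$. Let $\Omega$ consist of the points in these sets at which $|u|\leq1/\eta$. Then
\[
\|1_\Omega w(u)b\|_{L^2(I;L^{q'}\cap L^{r'})}\lesssim\eta^{-C'}\|b\|_Y.
\]

Off $\Omega$, either $|u|\leq2\eta^{1/2}$, or $|u|>1/\eta$, or $|u-v|>\eta^{1/2}$. On the first set $w(u)\lesssim\eta$. The other two have measure $O(\eta)$ at each time. As $w(u)$ is bounded in $L^1\cap L^\nu$, it follows that $1_{\Omega^c}w(u)=O(\eta^{c'})$ in $L^{6/5}\cap L^{d/2}$ for some $c'>0$. We split $|V_*|+|\nabla V_*|$ in the same way, using a ball of radius $1/\eta$. By \eqref{holder},
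\[
\|W_ub\|_{Z'}\lesssim\eta^{c'}\|b\|_Z+\eta^{-C'}\|b\|_Y,
\]
and it remains to optimize in $\eta$.
\end{proof}

From now on we put $c=c_0^2/2$. Combining the two lemmas,
\begin{equation}\label{gain}
\|W_u(1-\Pi_K)G_\pm h\|_{Z'}\lesssim_AK^{-2c}\|h\|_{Z'}\qtq{if}\|u\|_{\mathcal E}\leq A,\quad K\geq1.
\end{equation}

\section{Nonradiative solutions}\label{S3}

A solution $u\in L^\infty(\R;H^1)$ with coefficient $f$ is \emph{nonradiative} if $e^{-it\Delta}u(t)\rightharpoonup0$ both as $t\to\infty$ and as $t\to-\infty$. By the Duhamel formula, this is equivalent to
\begin{equation}\label{nonrad}
u=G_-F(u)=G_+F(u).
\end{equation}
Standing waves are nonradiative. Nonradiative solutions also arise as limits, in the following way.

\begin{lemma}[Compactness]\label{L:cpt}
Let $f_n$ be coefficients with $[f_n]_2$ bounded that converge locally uniformly to a coefficient $f$. Let $u_n$ be solutions with coefficients $f_n$ on $(-t_n,\infty)$, uniformly bounded in $H^1$, where $t_n\to\infty$ or $t_n\equiv\infty$. Suppose that for each $t$ and both signs,
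\[
u_n(t)-G_\pm\bigl[1_{(-t_n,\infty)}F_n(u_n)\bigr](t)\to0\quad\text{as distributions}.
\]
Then along a subsequence, $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t$, where $u$ is a nonradiative solution with coefficient $f$.
\end{lemma}

\begin{proof}
As $\partial_tu_n$ is bounded in $H^{-1}$, a subsequence converges weakly in $H^1$ and strongly in $L^2_{\rm loc}$ at every time. For each $s$, the functions $F_n(u_n(s))$ are bounded in $L^{r'}$ and converge locally in measure, hence weakly, to $F(u(s))$. If $\psi$ is Schwartz, then $\|e^{is\Delta}\psi\|_{L^r}$ is integrable in $s$. Pairing with $\psi$ and using dominated convergence yields \eqref{nonrad}.
\end{proof}

We next show that the high frequencies of $F(u)$ are smaller than any external source that produces them.

\begin{proposition}\label{P:high}
Let $f$ be a coefficient and $\|u\|_{\mathcal E}+\|u\|_{L^\infty_{t,x}}\leq A$. Suppose that
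\[
u=G_-[F(u)+R]+B,\qtq{where}\|R\|_{Z'}+\|B\|_Z\leq\mu.
\]
Then for all $m\geq1$ and $K\geq1$,
\[
\|(1-\Pi_K)F(u)\|_{Z'}\lesssim_{A,m}K^{-m}+\mu K^{-c}+\mu^{1-c}\|B\|_Y^c.
\]
\end{proposition}

\begin{proof}
Denote the left side by $\beta(K)$, and note that $\beta(K)\lesssim1$ for all $K>0$. Let
\[
K_1=K^{1-\frac{c}{m+1}}\qtq{and}v=\Pi_{K_1}u.
\]
Then $\|v\|_{\mathcal E}\lesssim1$, and $\partial_{t,x}^\alpha v=O(K_1^{|\alpha|})$ in $L_t^\infty(L^2\cap L^\infty)$. We may write $F(v)=V_*v+\tilde g(x,|v|^2)|v|^2v$ with $\tilde g$ smooth. By the chain rule, $\partial_{t,x}^\alpha F(v)=O(K_1^{|\alpha|})$ in $L_t^\infty(L^1\cap L^\infty)$. Taking $|\alpha|$ large, we find
\[
\|(1-\Pi_K)F(v)\|_{Z'}\lesssim K^{-m}.
\]
To estimate $F(u)-F(v)$, we write
\[
u-v=(1-\Pi_{K_1})G_-\bigl[(1-\Pi_{K_1/2})F(u)+R\bigr]+(1-\Pi_{K_1})B
\]
and apply \eqref{ptwise}, \eqref{gain}, and Lemma~\ref{L:W}. This gives
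\[
\beta(K)\lesssim K^{-m}+K_1^{-2c}\bigl[\beta(K_1/2)+\mu\bigr]+\mu^{1-c}\|B\|_Y^c.
\]
Suppose that $\beta(K)\lesssim K^{-\gamma}+\mu$ for some $0\leq\gamma\leq m$ and all $K\geq1$. Then
\[
\beta(K)\lesssim K^{-\min\{\gamma+c,m\}}+\mu K^{-c}+\mu^{1-c}\|B\|_Y^c.
\]
As $\|B\|_Y\lesssim\mu$, this step can be repeated. Starting from $\gamma=0$, we reach the claim in finitely many steps.
\end{proof}

\begin{proposition}[Regularity]\label{P:reg}
There exists $k_0\geq2$ such that every nonradiative solution with coefficient $f$ and $\|u\|_{L_t^\infty H^1}\leq A$ satisfies
\[
\|u\|_{C^8(\R^{1+d})}\leq C(A,[f]_{k_0}).
\]
\end{proposition}

\begin{proof}
We first bound $u$ in $L^\infty$. Let $\dot u$ and $\dot F$ be difference quotients in time of $u$ and $F(u)$, with a common step. Then $\dot u=G_-\dot F$ and $X:=\|\dot F\|_{Z'}<\infty$. By Lemma~\ref{L:lin}, we have $\|\dot u\|_Z\lesssim X$ and
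\[
\|\dot u\|_Y\leq\|\Pi_K\dot u\|_Y+\|(1-\Pi_K)\dot u\|_Y\lesssim K+K^{-c_0}X.
\]
By \eqref{ptwise} and Lemma~\ref{L:W}, it follows that $X\lesssim K+K^{-c_0}X$. Choosing $K$ large gives $\|\dot u\|_Z\lesssim1$, uniformly in the step.

Since $d\leq5$, we have $q>\frac d2$. Choose $m<q$ so close to $q$ that $m>\max\{2,\frac d2\}$ and $\frac{m}{m-2}\leq\nu$. Set $n(t)=\|\dot u(t)\|_{L^m+L^r}$. Then $\|\dot F(t)\|_{L^{m'}\cap L^{r'}}\lesssim n(t)$, so the dispersive estimate gives $n\lesssim\kappa*n$, where
\[
\kappa(t)=t^{-(\frac d2-\frac dm)}1_{(0,1]}(t)+t^{-\frac54}1_{(1,\infty)}(t).
\]
As $\frac d2-\frac dm<1$, a high convolution power of $\kappa$ is $O(\jb{t}^{-5/4})$. We also know that $\|n\|_{L^2(I)}\lesssim1$ on unit intervals. Hence $n\lesssim1$, and so $\partial_tu$ is bounded in $L_t^\infty(L^m+L^r)$. At each time we now have
\[
\Delta u=f(x,|u|^2)u-i\partial_tu,
\]
where the potential lies in $L^\nu$, the source lies uniformly in $L^m_{\rm loc}$, and $\nu,m>\frac d2$. The local boundedness estimate for elliptic equations \cite[Theorem~4.1]{HL} gives $\|u\|_{L^\infty_{t,x}}\lesssim1$.

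Proposition~\ref{P:high} with $R=B=0$ and Lemma~\ref{L:lin} now yield $\|(1-\Pi_K)u\|_Y\lesssim K^{-12}$. By Bernstein, $\|(\Pi_{2K}-\Pi_K)u\|_{C^8}\lesssim K^{8+\frac{d+1}2-12}$, which is summable over dyadic $K\geq1$.
\end{proof}

The last result of this section reduces the classification problem to a statement about $|u|$.

\begin{lemma}\label{L:static}
If $u$ is nonradiative and $|u|$ is independent of $t$, then $u$ is a standing wave.
\end{lemma}

\begin{proof}
The potential $U=f(x,|u|^2)$ is bounded and independent of $t$. Let $b$ be the smooth projection of $u$ to time frequencies larger than $4K$ in absolute value. Then $b=(1-\Pi_K)G_-(Ub)$, so \eqref{gain} gives $\|Ub\|_{Z'}\lesssim K^{-2c}\|Ub\|_{Z'}$. Thus $b=0$ for large $K$.

By the Paley--Wiener theorem, $u(\cdot,x)$ extends to an entire function of exponential type for each $x$. The identity $u(t,x)\overline{u(\bar t,x)}=|u(0,x)|^2$ persists for $t\in\C$. So where $Q:=u(0)$ is nonzero, this entire function has no zeros. Hadamard's theorem then gives $u(t,x)=e^{i\omega(x)t}Q(x)$ with $\omega(x)\in\R$. As $\nabla u$ is bounded uniformly in $t$, the function $\omega$ is locally constant on $\{Q\neq0\}$.

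Let $\omega_0$ be one of its values. Averaging $e^{-i\omega_0t}u$ in time, we see that $Q_0=Q1_{\{\omega=\omega_0\}}$ solves $-\Delta Q_0+\omega_0Q_0+UQ_0=0$. By unique continuation \cite{JK}, $Q_0$ cannot vanish on a nonempty open set. Hence $\omega$ takes no other value.
\end{proof}

\section{A rigidity theorem}\label{S4}

In this section we prove the key result of the paper.

\begin{theorem}[Rigidity]\label{T:R}
For generic $g\in\G$, every nonradiative solution with coefficient in $\HH(g)$ is a standing wave.
\end{theorem}

Let $\mathcal N_n(g)$ be the set of nonradiative solutions with coefficient in $\HH(g)$ and $\|u\|_{L_t^\infty H^1}\leq n$. It is invariant under space-time translations. Define
\[
\OO_n=\bigl\{g\in\G:\ \bigl|\partial_t|u|^2(0,0)\bigr|<\tfrac1n\ \text{ for all }u\in\mathcal N_n(g)\bigr\}.
\]
By Lemma~\ref{L:static}, the conclusion of Theorem~\ref{T:R} holds on $\bigcap_n\OO_n$. By Baire's theorem, it suffices to show that each $\OO_n$ is open and dense.

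\begin{lemma}
The set $\OO_n$ is open.
\end{lemma}

\begin{proof}
Suppose that $g_j\to g$, and that $u_j\in\mathcal N_n(g_j)$ satisfy $|\partial_t|u_j|^2(0,0)|\geq\frac1n$. Along a subsequence, their coefficients converge to an element of $\HH(g)$. By Lemma~\ref{L:cpt} and Proposition~\ref{P:reg}, a further subsequence of $u_j$ converges in $C^1_{\rm loc}$ to some $u\in\mathcal N_n(g)$. Thus $g\notin\OO_n$.
\end{proof}

\begin{proposition}
The set $\OO_n$ is dense.
\end{proposition}

\begin{proof}
Fix $g\in\G$ and $k>k_0$, and write $\eps=\frac1n$. We construct $g_\lambda\in\G$ such that $\|g_\lambda-g\|_{k-1}\to0$ as $\lambda\to\infty$ and $g_\lambda\in\OO_n$ for all large $\lambda$. As $k$ is arbitrary, this suffices.

\emph{Step 1: The perturbation.} Consider all $g'\in\G$ with $\|g'-g\|_{k_0}\leq1$ and all $u\in\mathcal N_n(g')$. By Proposition~\ref{P:reg}, there is a constant $C_0\geq1$ that bounds every derivative of order at most $8$ of $u$ and of $\rho=|u|^2$.

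If $\sigma>0$, there is also a radius $R_0$ such that
\begin{equation}\label{far}
|\partial_t\rho(t,x)|<\eps\qtq{for}|x|\geq R_0
\end{equation}
whenever the coefficient of such a solution is $V+g'$. Indeed, as $|x_j|\to\infty$, the translates by $x_j$ of such coefficients tend to zero locally uniformly. By Lemma~\ref{L:cpt} and \eqref{nonrad}, the translated solutions tend to zero weakly, and hence in $C^1_{\rm loc}$.

Put $\delta=\eps/(20C_0)$ and $L=20C_0/\delta$. Let $\Lambda=\delta\Z^d$ if $\sigma=0$, and let $\Lambda=\delta\Z^d\cap\{|z|\leq R_0+1\}$ if $\sigma>0$. Choose $\chi\in C_c^\infty(\{|x|<\frac\delta2\})$ equal to one for $|x|\leq\frac\delta4$, and $\zeta\in C_c^\infty((0,\infty))$ equal to one on $[(\frac{\eps}{4C_0})^2,C_0]$. We define
\[
g_\lambda(x,s)=g(x,s)+\lambda^{-k}\zeta(s)\sum_{z\in\Lambda}\chi(x-z)\cos\bigl(\lambda[s+L|x-z|^2]\bigr).
\]
Then $\|g_\lambda-g\|_{k-1}\lesssim\lambda^{-1}$. Here and below, implicit constants may depend on everything fixed so far, but not on $\lambda$.

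Suppose that $g_\lambda\notin\OO_n$ along a sequence $\lambda\to\infty$. Then there are $u=u_\lambda\in\mathcal N_n(g_\lambda)$ with $|\partial_t\rho(0,0)|\geq\eps$. By the form of the elements of $\HH(g_\lambda)$,
\begin{equation}\label{pert}
u=G_\pm\bigl[F(u)+\lambda^{-k}S\bigr],\qquad S=\sum_{z\in\Lambda'}\chi(x-z)\zeta(\rho)u\cos(\lambda\phi_z).
\end{equation}
Here $F$ is associated with a coefficient in $\HH(g)$, the set $\Lambda'$ is a translate of $\Lambda$, and
\[
\phi_z(t,x)=\rho(t,x)+L|x-z|^2.
\]
There exists $z_0\in\Lambda'\cap[-\frac\delta2,\frac\delta2]^d$; when $\sigma>0$, this follows from \eqref{far}. As $|\partial_t\rho|\leq2C_0|u|$, our choices of $\delta$ and $\zeta$ ensure that
\begin{equation}\label{moving}
|\partial_t\rho|\geq\tfrac\eps2,\quad|u|\geq\tfrac{\eps}{4C_0},\quad\zeta(\rho)=1\qtq{for}|t|\leq2\delta,\quad|x-z_0|\leq\tfrac\delta2.
\end{equation}

We record two further facts. First, $L\leq\nabla_x^2\phi_z\leq3L$. Hence $\phi_z(t,\cdot)$ has a unique critical point $x_z(t)$, and
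\begin{equation}\label{crit}
|x_z(t)-z|\leq\tfrac\delta8,\qquad|\nabla\phi_z(t,x)|\sim|x-x_z(t)|.
\end{equation}
Second, $\rho(t)$ is uniformly Lipschitz and bounded in $L^1$. Thus at each time, only $O(1)$ of the balls $\{|x-z|\leq\frac\delta2\}$ meet the set where $\rho\in\operatorname{supp}\zeta$. In other words, only $O(1)$ terms of $S$ are active at any time.

We write
\[
N=\lambda^{\frac12}\qtq{and}\mu=N^{-\frac{d+2}2}=N^{-\frac d{q'}}.
\]

\emph{Step 2: The size of the response.} We claim that
\begin{equation}\label{wkb}
G_-S=B+G_-R,\qtq{with}\|B\|_Z+\|R\|_{Z'}\lesssim\mu,\quad\|B\|_Y\lesssim N^{-\frac14}\mu.
\end{equation}
Consider one term $a_0e^{i\lambda\phi}$ of $S$, where $\phi=\pm\phi_z$ and $a_0=\frac12\chi(x-z)\zeta(\rho)u$. Let $\varkappa=\jb{N\nabla\phi}$, so that $\varkappa\sim\jb{N(x-x_z(t))}\lesssim N$ on the support of $a_0$. A direct computation gives
\[
\LL(be^{i\lambda\phi})=\lambda e^{i\lambda\phi}(-\varkappa^2b+\mathcal Tb),\qquad\mathcal Tb=(1-\partial_t\phi+i\Delta\phi)b+2i\nabla\phi\cdot\nabla b+\lambda^{-1}\LL b.
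\]
Setting $a_{j+1}=\mathcal T(\varkappa^{-2}a_j)$, we obtain
\begin{equation}\label{wkb2}
a_0e^{i\lambda\phi}=\LL\bigl[-\lambda^{-1}\varkappa^{-2}(a_0+a_1)e^{i\lambda\phi}\bigr]+a_2e^{i\lambda\phi}.
\end{equation}
Say that $b$ has order $j$ if $|\partial_{t,x}^\alpha b|\lesssim\varkappa^j(N/\varkappa)^{|\alpha|}$ for the derivatives that occur in this construction. At most four derivatives fall on $a_0$ and on $\nabla\phi$. Now $a_0$ has order $0$ and $N\nabla\phi$ has order $1$. Hence $\varkappa^{-2}$ has order $-2$ and $\mathcal T$ preserves the order. It follows that $|a_j|\lesssim\varkappa^{-2j}$ for $j\leq2$.

Summing \eqref{wkb2} over $z$ and the sign gives $S=\LL B+R$. At each time, $B$ and $R$ are supported in $O(1)$ balls, on which $|B|\lesssim N^{-2}\varkappa^{-2}$ and $|R|\lesssim\varkappa^{-4}$. Since $d\leq5$, we have $2q>d$ and $4q'>d$. Therefore
\[
\|B(t)\|_{L^q}\lesssim N^{-2-\frac dq}=\mu,\qquad\|R(t)\|_{L^{q'}\cap L^{r'}}\lesssim N^{-\frac d{q'}}=\mu.
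\]
Using $\varkappa^{-2}\leq\varkappa^{-(\frac d2-\frac34)}$, we also find $\|B(t)\|_{L^2}\lesssim N^{-1/4}\mu$. Finally, $B$ is bounded in $L^1$, so $e^{-it\Delta}B(t)\rightharpoonup0$ as $t\to-\infty$ and $G_-\LL B=B$. This proves \eqref{wkb}.

By \eqref{pert} and \eqref{wkb}, Proposition~\ref{P:high} applies with $\lambda^{-k}R$ and $\lambda^{-k}B$. Its constants are independent of $\lambda$, because the coefficient of $F$ lies in $\HH(g)$. Taking $m=k+d$, we conclude that
\begin{equation}\label{small}
\|(1-\Pi_K)F(u)\|_{Z'}=o(\lambda^{-k}\mu),\qtq{where}K=\tfrac{\eps\lambda}{10}.
\end{equation}

\emph{Step 3: An upper bound for the radiation.} Let
\[
\mathcal Rh(t)=i(G_--G_+)h(t)=\int_\R e^{i(t-s)\Delta}h(s)\,ds.
\]
By \eqref{pert}, $\mathcal RS=-\lambda^k\mathcal RF(u)$. By \eqref{small} and Lemma~\ref{L:lin}, there exists $t_\lambda\in[0,\delta]$ such that
\[
\|\mathcal R[(1-\Pi_K)F(u)](t_\lambda)\|_{L^q+L^r}=o(\lambda^{-k}\mu).
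\]
Let $x_\lambda=x_{z_0}(t_\lambda)$. Fix any $\psi$ with $\hat\psi\in C_c^\infty(\{|\xi|^2>\frac\eps4\})$, and put $\psi_\lambda(x)=\psi(N(x-x_\lambda))$. The free wave $e^{i(s-t_\lambda)\Delta}\psi_\lambda$ has time frequencies larger than $2K$ in absolute value, so it is annihilated by $\Pi_K$. Thus $\mathcal R[\Pi_KF(u)](t_\lambda)$ is orthogonal to $\psi_\lambda$. As $\|\psi_\lambda\|_{L^{q'}\cap L^{r'}}\lesssim\mu$ and $\mu^2=N^{-d-2}$, we deduce
\begin{equation}\label{upper}
I_\lambda:=N^{d+2}\langle\mathcal RS(t_\lambda),\psi_\lambda\rangle\to0.
\end{equation}

\emph{Step 4: Computation of the radiation.} Changing variables,
\[
I_\lambda=\int_\R\int_{\R^d}S\bigl(t_\lambda+\tfrac\tau\lambda,x_\lambda+\tfrac yN\bigr)\overline{e^{i\tau\Delta}\psi(y)}\,dy\,d\tau.
\]
The inner integral is $O(\jb{\tau}^{-d/2})$, uniformly in $\lambda$. To see this, fix $\tau$ and consider one of the $O(1)$ active terms. By \eqref{crit}, its phase $\Phi(y)=\pm\lambda\phi_z$ satisfies $|\nabla\Phi|\sim|y-y_z|$ for some $y_z$. The derivatives of $\Phi$ of orders $2$ through $8$ are bounded. The amplitude, which includes $\overline{e^{i\tau\Delta}\psi}$, is $O(\jb{\tau}^{-d/2})$ together with its derivatives. We integrate by parts $d+1$ times using $(1+|\nabla\Phi|^2)^{-1}(1-i\nabla\Phi\cdot\nabla)$. This gains the integrable factor $\jb{y-y_z}^{-d-1}$.

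Pass to a subsequence along which, at the point $(t_\lambda,x_\lambda)$,
\[
u\to u_*,\qquad\partial_t\rho\to\gamma,\qquad\nabla_x^2\phi_{z_0}\to H,\qquad\lambda\phi_{z_0}\to\theta\pmod{2\pi}.
\]
By \eqref{moving}, $u_*\neq0$ and $|\gamma|\geq\frac\eps2$. The matrix $H$ is positive definite. As $\nabla\phi_{z_0}$ vanishes at $(t_\lambda,x_\lambda)$, Taylor's theorem and dominated convergence give
\[
I_\lambda\to u_*\int_\R\int_{\R^d}\cos\bigl(\theta+\gamma\tau+\tfrac12y\cdot Hy\bigr)\overline{e^{i\tau\Delta}\psi(y)}\,dy\,d\tau.
\]
The Fourier transform in $y$ of the cosine has the form
\[
e^{-i|\gamma|\tau}\Gamma(\xi)+e^{i|\gamma|\tau}\overline{\Gamma(\xi)},
\]
where $\Gamma$ is a nonzero multiple of $e^{\pm\frac i2\xi\cdot H^{-1}\xi}$. We apply Plancherel in $y$ and then Fourier inversion in the variable $|\xi|^2$. The second term contributes nothing, and we find that $\lim I_\lambda$ is a nonzero multiple of
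\[
\int_{|\xi|^2=|\gamma|}\Gamma(\xi)\overline{\hat\psi(\xi)}\,dS(\xi).
\]
The subsequence was chosen independently of $\psi$. We may therefore take $\hat\psi=\Gamma$ on the sphere $|\xi|^2=|\gamma|$, and this contradicts \eqref{upper}. The proposition follows, and with it Theorem~\ref{T:R}.
\end{proof}

\section{Bound states of equal energy}\label{S5}

Theorem~\ref{T:R} leaves open the possibility that a solution drifts slowly along a family of bound states. In this section we assume $\sigma\geq1$ and exclude such families. By an \emph{orbit} we mean a set $\{e^{i\theta}Q:\theta\in\R\}$, and we write $E=E_{V+g}$.

\begin{theorem}\label{T:B}
Let $\sigma\geq1$. For generic $g\in\G$, the following holds. Let $\Sigma$ be a set of bound states of $V+g$ that is bounded in $H^1$, and compact and connected in $\dot H^1$. If $E$ is constant on $\Sigma$, then $\Sigma$ lies in a single orbit.
\end{theorem}

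By Proposition~\ref{P:reg}, a bound state $Q$ tends to zero at infinity. Hence $f(x,|Q|^2)=o(|x|^{-1})$. By Kato's theorem on the absence of positive eigenvalues \cite{Kato}, we have $\omega\geq0$ in \eqref{qeq} if $Q\neq0$. By \eqref{qeq}, $\omega$ is continuous on $\Sigma\setminus\{0\}$.

Let $\B_n^0$ and $\B_n^+$ be the sets of bound states with $\|Q\|_{H^1}\leq n$ for which $\omega=0$ and $\frac1n\leq\omega\leq n$, respectively. We regard them as subsets of the real Banach spaces $X^0=\dot H^1\cap L^\infty$ and $X^+=H^1\cap L^\infty$.

\begin{lemma}\label{L:fd}
Let $*\in\{0,+\}$.
\begin{itemize}
\item[(i)] If $g_j\to g$ and $Q_j\in\B_n^*(g_j)$, then a subsequence converges in $X^*$ to an element of $\B_n^*(g)$.
\item[(ii)] The energy is smooth on $X^*$, and $\B_n^*$ is covered by the images of finitely many smooth maps from open subsets of Euclidean spaces into $X^*$.
\end{itemize}
\end{lemma}

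\begin{proof}
We write \eqref{qeq} as
\begin{equation}\label{qeq2}
Q+(-\Delta+\omega)^{-1}F(Q)=0.
\end{equation}
For (i), Proposition~\ref{P:reg} gives a subsequence along which $Q_j$ converges locally uniformly and $\omega_j$ converges. As $\jb{x}F_j(Q_j)$ is bounded in $L^1\cap L^\infty$, the functions $F_j(Q_j)$ converge in $L^1\cap L^\infty$. Now \eqref{qeq2} gives convergence in $X^*$.

For (ii), note that $X^*\subset L^6\cap L^\infty$. Since $F(Q)-VQ$ vanishes to third order at $Q=0$, the map $F$ is smooth from $X^*$ into $\jb{x}^{-1}(L^2\cap L^\infty)$. By Hardy's inequality, this space embeds in $\dot H^{-1}$. Thus $E$ is smooth, and the left side of \eqref{qeq2} is a smooth map into $X^*$ (jointly in $Q$ and $\omega>0$ when $*=+$). Its derivative in $Q$ is the identity plus $(-\Delta+\omega)^{-1}F'(Q)$. The latter operator is compact, as one sees by truncating $F'(Q)$ to a large ball. By the Lyapunov--Schmidt reduction, the solutions of \eqref{qeq2} lie locally in a smooth finite-dimensional manifold. As $\B_n^*$ is compact by (i), the claim follows.
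\end{proof}

We enlarge each parametrization $\xi\mapsto Q(\xi)$ in Lemma~\ref{L:fd} to $(a,\xi)\mapsto aQ(\xi)$, $a>0$, and pull back $E$ (and $M$, when $*=+$) to the parameter space. At parameters that correspond to nonzero bound states, we then have
\begin{equation}\label{dE}
dE=0\quad\text{if }*=0,\qquad dE=-\tfrac\omega2\,dM\neq0\quad\text{if }*=+.
\end{equation}

\begin{lemma}\label{L:mod}
A connected subset of $\dot H^1$ consisting of bound states with the same modulus lies in a single orbit.
\end{lemma}

\begin{proof}
We may assume that the common density $\rho$ is not identically zero. The bound states are then eigenfunctions of the single operator $-\Delta+f(x,\rho)$. It has countably many eigenvalues, so $\omega$ is constant on the set. The eigenspace is finite-dimensional, by the compactness used in Lemma~\ref{L:fd}. Its elements with density $\rho$ form a real algebraic set. Hence any two of our bound states are joined by a continuous semialgebraic path $Q_\tau$, $0\leq\tau\leq1$, of eigenfunctions with density $\rho$. The preimage of a real hyperplane under such a path has a uniformly bounded number of components. (See \cite{BCR} for both facts.)

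For $\rho(x)>0$, let $\vartheta(x)$ be the net change in the argument of $Q_\tau(x)$. Then $Q_1=e^{i\vartheta}Q_0$ and $\vartheta$ is $C^2$. Applying the bound above to the equation $\Im[Q_\tau(x)\overline{Q_0(x)}]=0$, we see that $\vartheta$ is bounded. The vector field
\[
\rho\nabla\vartheta=\Im(\bar Q_1\nabla Q_1)-\Im(\bar Q_0\nabla Q_0)
\]
is divergence free. We test it against $\nabla[\vartheta\,\eta(|Q_0|/\eps)]$, where $\eta$ is a smooth nonnegative function that vanishes on $[0,1]$ and equals one on $[2,\infty)$. This gives
\[
\int\eta(|Q_0|/\eps)\,\rho|\nabla\vartheta|^2\,dx\lesssim\int_{\eps\leq|Q_0|\leq2\eps}|\nabla Q_0|^2+|\nabla Q_1|^2\,dx,
\]
and the right side tends to zero with $\eps$. Thus $\vartheta$ is locally constant, and unique continuation shows that $Q_1$ is a constant multiple of $Q_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Fix $n\geq1$, $z\in\mathbb Q^d$, and rationals $0<s_1<s_2<s_3$. Let $\mathcal C$ be the set of $g$ that admit bound states $Q_1,Q_2,Q_3$ of equal energy, with $|Q_j(z)|^2=s_j$, such that one of the following holds:
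\begin{itemize}
\item[(a)] all $Q_j$ belong to $\B_n^0$;
\item[(b)] all $Q_j$ belong to $\B_n^+$ and have equal mass.
\end{itemize}
By Lemma~\ref{L:fd}(i), $\mathcal C$ is closed. We claim that it has empty interior.

Fix $g\in\G$. For $i=1,2$, choose smooth $h_i$ compactly supported in $\{|x-z|<\delta\}\times(s_i,s_{i+1})$ with $\frac12\iint h_i\,ds\,dx=1$. We take the supports in $s$ independent of $\delta$. Set $g_\tau=g+\tau_1h_1+\tau_2h_2$, where $\tau\in\R^2$ is so small that $\|g_\tau-g\|_{k_0}\leq1$. Suppose that $g_\tau\in\mathcal C$, with bound states $Q_1,Q_2,Q_3$. By Proposition~\ref{P:reg}, the functions $|Q_j|^2$ are Lipschitz uniformly in $\delta$ and $\tau$. If $\delta$ is small enough, it follows that $h_i(x,|Q_j|^2)\equiv0$. Thus the $Q_j$ are also bound states of $V+g$, and
\[
E_{V+g_\tau}(Q_j)=E(Q_j)+\sum_{i<j}\tau_i.
\]
Consequently
\begin{equation}\label{tau}
\tau=\bigl(E(Q_1)-E(Q_2),\,E(Q_2)-E(Q_3)\bigr).
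\end{equation}
We view the right side as a smooth map on a product of three parameter spaces for $V+g$, and use \eqref{dE}. In case (a), its derivative vanishes at $(Q_1,Q_2,Q_3)$. In case (b), the equations $M(Q_1)=M(Q_2)=M(Q_3)$ define a submanifold, on which the derivative at this point has rank at most one. In both cases $\tau$ is a critical value. By Sard's theorem, $g_\tau\notin\mathcal C$ for almost every small $\tau$. This proves the claim.

Now let $g$ lie outside all of the countably many sets $\mathcal C$, and suppose that $\Sigma$ is not contained in an orbit. Assume first that $\omega=0$ on $\Sigma\setminus\{0\}$. By Lemma~\ref{L:mod}, there exists $z\in\mathbb Q^d$ such that $|Q(z)|^2$ is not constant on $\Sigma$. It then takes three positive rational values. This gives (a), a contradiction.

Otherwise, some nonzero $Q_*\in\Sigma$ has $\omega>0$. Intersect $\Sigma$ with a small closed neighborhood of the orbit of $Q_*$, and let $\Sigma'$ be the component containing $Q_*$. As $\Sigma$ is compact and connected, $\Sigma'$ reaches the boundary of this neighborhood. Thus $\Sigma'$ is not contained in an orbit, and $\Sigma'\subset\B_n^+\setminus\{0\}$ for some $n$. By Lemma~\ref{L:fd}(i), $M$ is continuous on $\Sigma'$. By \eqref{dE}, the points of $\Sigma'$ are critical points of $M$ on the regular part of a level set of $E$. By Sard's theorem, the interval $M(\Sigma')$ has measure zero, so $M$ is constant on $\Sigma'$. Using Lemma~\ref{L:mod} as before, we arrive at (b), which is again a contradiction.
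\end{proof}

\section{Proof of the main results}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $g$ be as in Theorem~\ref{T:R}, and let $u$ be a bounded solution. As $F(u)\in L_t^\infty L_x^1$, the dispersive estimate shows that $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$. Extending $F(u)$ by zero to $t<0$, we have
\begin{equation}\label{duh}
u(t)=e^{it\Delta}u_0+G_-F(u)(t)=e^{it\Delta}u_++G_+F(u)(t)\qtq{for}t\geq0.
\end{equation}
Both free waves tend to zero in $L^m$ for $2<m\leq q$.

\emph{Step 1: The decomposition.} Let $t_n\to\infty$ and $x_n\in\R^d$. Along a subsequence, the translates of $V+g$ by $x_n$ converge to some $f\in\HH(g)$. By \eqref{duh}, Lemma~\ref{L:cpt} applies to $u(t_n+\cdot,x_n+\cdot)$. By Theorem~\ref{T:R}, every weak limit $Q$ of $u(t_n,x_n+\cdot)$ along this subsequence is a bound state of $f$.

If $|x_n|\to\infty$, then $f$ has no linear part. In this case \eqref{nonrad}, Lemma~\ref{L:lin}, and \eqref{holder} give
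\[
\|Q\|_{L^q+L^r}\lesssim\|w(Q)\|_{L^1\cap L^\nu}\|Q\|_{L^q+L^r}.
\]
Hence either $Q=0$ or $\|Q\|_{H^1}\geq c_1$, where $c_1>0$ depends only on $g$.

We now extract profiles one at a time. Suppose that $Q_1,\dots,Q_J$ have been found. If $u(t_n)-\sum_jQ_j(\cdot-x_{j,n})$ does not tend to zero in $L^3$, then by Lions' lemma \cite{Lions}, some sequence of its translates has a nonzero weak limit along a subsequence. The new centers diverge from the previous ones, so this limit is also a weak limit of translates of $u(t_n)$. We call it $Q_{J+1}$. Weak convergence gives
\[
\sum_j\|Q_j\|_{H^1}^2\leq\sup_{t\geq0}\|u(t)\|_{H^1}^2,
\]
and at most one sequence of centers stays bounded. The process therefore stops after a bounded number of steps. We obtain \eqref{decomp} with $e_n\to0$ in $L^3$, and hence in $L^m$ for $2<m<q$. If $\sigma>0$, the only coefficient at infinity is zero. In that case $J\leq1$, and we may take $x_{1,n}=0$.

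\emph{Step 2: Strong convergence.} Suppose that $d=5$ or $\sigma\geq1$. Put
\begin{gather*}
\tilde e_n=e_n+e^{it_n\Delta}(u_+-u_0),\\
h_n(s)=F(u)(t_n+s)-\sum_{j=1}^Je^{i\omega_js}F_j(Q_j)(\cdot-x_{j,n}).
\end{gather*}
Then $\tilde e_n\to0$ in $L^3$. By \eqref{duh} and \eqref{nonrad},
\begin{equation}\label{dd}
e_n=G_+h_n(0)\qtq{and}\tilde e_n=G_-h_n(0).
\end{equation}
Let $\partial=\partial_x^\alpha$ with $|\alpha|\leq1$. Let $P=1$ if $d=5$, and let $P=P_{>N_0}$ for a fixed small $N_0>0$ otherwise. We claim that
\begin{equation}\label{goal}
\langle\partial e_n,P\partial e_n\rangle\to0.
\end{equation}
This gives the theorem when $d=5$. It also does so when $\sigma\geq1$, because the frequencies below $2N_0$ contribute $O(N_0)$ to $\|\nabla e_n\|_{L^2}$.

By the definition of $u_+$ and the dispersive estimate, $e^{-it_n\Delta}e_n\rightharpoonup0$ in $H^1$. We may therefore replace the second $e_n$ in \eqref{goal} by $\tilde e_n$. By \eqref{dd},
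\begin{equation}\label{dd2}
\langle\partial e_n,P\partial\tilde e_n\rangle=i\int_0^\infty\langle\partial h_n(s),\Psi_n(s)\rangle\,ds,\qtq{where}\Psi_n(s)=e^{is\Delta}P\partial\tilde e_n.
\end{equation}

We first treat large $s$. By \eqref{ptwise} and \eqref{locstr}, $\partial h_n$ is bounded in $L^2(I;L^1)$, uniformly over unit intervals $I$. If $d=5$, then \eqref{dd} and the dispersive estimate give
\[
\|\Psi_n(s)\|_{L^\infty}\lesssim\int_{-\infty}^0|s-s'|^{-\frac52}\|\partial h_n(s')\|_{L^1}\,ds'\lesssim s^{-\frac32}\qtq{for}s\geq1.
\]
If $\sigma\geq1$, then $\jb{x}\partial h_n$ obeys the same bound as $\partial h_n$. The kernel $K_t$ of $e^{it\Delta}$ satisfies
\[
|K_t(x)-K_t(x-y)|\lesssim|t|^{-\frac d2-1}\bigl(|x||y|+|y|^2\bigr).
\]
As the kernel of $P_{\leq N_0}$ has integral one, the kernel of $e^{it\Delta}P_{>N_0}$ is $O_{N_0}(|t|^{-\frac d2-1}\jb{x})$. Hence $\|\jb{x}^{-1}\Psi_n(s)\|_{L^\infty}\lesssim_{N_0}s^{-3/2}$ for $s\geq1$. In both cases, the times $s\geq T$ contribute $O(T^{-1/2})$ to \eqref{dd2}, uniformly in $n$.

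It remains to consider $0\leq s\leq T$ for fixed $T$. By \eqref{ptwise}, $|\partial h_n|$ is controlled by a sum of $J+1$ terms $W_v(|v|+|\nabla v|)$. Here $v$ is either $u(t_n+\cdot)$ or a translated standing wave. Using \eqref{locstr}, Lemma~\ref{L:W}, and Strichartz,
\[
\int_0^T|\langle\partial h_n,\Psi_n\rangle|\,ds\lesssim_T\sum_v\|W_v1_{[0,T]}\Psi_n\|_{Z'}\lesssim\|1_{[0,T]}\Psi_n\|_Y^{c_0}.
\]
We use \eqref{ls} for the frequencies above $N$ and Young's inequality for those below $N$. This gives
\[
\|1_{[0,T]}\Psi_n\|_Y\lesssim N^{-\frac12}+C(N,T)\|\tilde e_n\|_{L^3}.
\]
Sending $n\to\infty$, then $N\to\infty$, and then $T\to\infty$ proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $g$ satisfy the conclusions of Theorems~\ref{T:R} and~\ref{T:B}. By Theorem~\ref{T2}, with $J\leq1$ and $x_{1,n}=0$, the continuous curve $v(t)=u(t)-e^{it\Delta}u_+$, $t\geq0$, is precompact in $\dot H^1$. Its set $\Sigma$ of limit points as $t\to\infty$ is nonempty, compact, and connected. It is bounded in $H^1$ and consists of bound states. If $v(t_n)\to Q$, then the decay of $e^{it\Delta}u_+$ and conservation of energy give
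\[
E(Q)=E(u_0)-\tfrac12\|\nabla u_+\|_{L^2}^2.
\]
Thus $E$ is constant on $\Sigma$, and Theorem~\ref{T:B} shows that $\Sigma$ lies in a single orbit. This is the desired convergence in $\dot H^1$. If $d=5$, the curve is precompact in $H^1$, so the convergence holds there as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Suppose that $\|u(t)\|_{L^3}\to0$. Then $\|w(u(t))\|_{L^{d/2}}\to0$. By \eqref{ptwise} and the endpoint Strichartz estimate, $u\in L^2([T,\infty);W^{1,q})$ for large $T$, and $u$ scatters in $H^1$.

Thus, if $u$ does not scatter, \eqref{decomp} holds with $J\geq1$ along some sequence. By weak convergence, the masses and kinetic energies of the $Q_j$ sum to at most the lower limits of those of $u(t_n)$. As $u(t_n)-\sum_jQ_j(\cdot-x_{j,n})\to0$ in $L^m$ for $2<m<q$, the potential energy of $u(t_n)$ converges to the sum of the potential energies of the $Q_j$. The conservation laws now give both inequalities.
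\end{proof}

\end{document}
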